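# Concentration rate and Lipschitz regularity at finite-time singularities of the harmonic map heat flow into $S^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite-time singularities of the harmonic map heat flow from a surface, with any number of bubbles and with no symmetry or holomorphicity assumption. When the target is the round $S^2$, we prove that the energy lost at a singular time $T$ concentrates at scale $O\big((T-t)|\log(T-t)|^{-1/2}\big)$ and that the map $u(T)$ is Lipschitz. The power of $T-t$ is optimal. When the target is any compact homogeneous space, we prove that $u(T)$ is continuous and that no neck forms, which confirms a conjecture of Topping for these targets. Both results come from testing the flow against its symmetries, which gives modulation equations whose errors are controlled by the dissipation.

**Keywords:** harmonic map heat flow, blow-up rate, body map, neck, modulation, homogeneous space

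**Contents.** 1 Introduction · 2 Notation · 3 Energy estimates in self-similar variables · 4 Continuity for homogeneous targets · 5 Quantization of the energy · 6 Modulation estimates · 7 $L^2$-estimate for the remainder · 8 Applying the modulation estimates · 9 Completion of the proof of Theorem 1.1

## 1 Introduction

Let $(\Sigma,g)$ be a closed Riemannian surface and let $N$ be a compact submanifold of a Euclidean space. This paper concerns smooth solutions of the harmonic map heat flow
$$
\partial_t u=(\Delta_g u)^\top,\qquad u:\Sigma\times[0,T)\to N,\qquad T<\infty, \tag{1.1}
$$
where $\top$ denotes the projection onto $T_uN$. For $N=S^2$ the right-hand side is $\Delta_g u+|\nabla u|^2u$. The flow decreases the energy
$$
E(u)=\frac12\int_\Sigma|\nabla u|^2 .
$$

Struwe [15] showed that $u$ extends smoothly to time $T$ outside finitely many *singular points*. The limit $u(T)$ is called the *body map*. Singular points do occur, by Chang, Ding and Ye [3]. Along suitable times, the energy lost at such a point is carried by finitely many harmonic spheres [5, 9, 10]. This description leaves two questions open: how fast do the bubbles concentrate, and how regular is the body map?

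For general targets, the concentration scale is $o(\sqrt{T-t})$, and Topping [18] gained a logarithmic factor along a sequence of times. In the same paper he constructed a smooth target for which $u(T)$ is discontinuous, and he conjectured that $u(T)$ is continuous when the target is real analytic. Waldron [20] proved that a scale $O((T-t)^{1/2+\alpha})$ with $\alpha>0$ would imply Hölder continuity.

More is known under structural assumptions. For corotational maps into $S^2$, Angenent, Hulshof and Matano [1] showed that the scale is $o(T-t)$. The rate $(T-t)|\log(T-t)|^{-2}$, predicted in [2], was realized by Raphaël and Schweyer [11] and by Dávila, del Pino and Wei [4]. For almost-holomorphic flows into Kähler manifolds of nonnegative bisectional curvature, Song and Waldron [14] obtained continuity, absence of necks and a power bound for the scale. He, Li and Song [6] have recently refined the analysis of almost-holomorphic flows.

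The closest result for arbitrary data is due to Waldron [22]. He proved continuity and absence of necks for $N=S^2$ by means of a weighted Łojasiewicz inequality. To our knowledge, no bound $O((T-t)^{1/2+\alpha})$ and no Hölder estimate for $u(T)$ were known for general flows into $S^2$, and continuity was open for $S^n$ with $n\ge3$.

We answer both questions for $S^2$, and we prove continuity for every homogeneous target. The method comes from Samuelian's proof [13] that $D$-equivariant flows on the disc do not blow up in finite time when $D\ge2$, which builds on Kim and Merle [8]. There the equation is tested against the generator of scaling. The resulting law for a corrected scale has a quadratic error, which the dissipation makes integrable, and the limiting case $D=2$ is decided by a logarithmically divergent norm. We use this mechanism in a setting where blow-up does occur and where no decomposition around a single bubble is available.

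**Theorem 1.1 (Concentration rate and Lipschitz regularity).** *Let $N=S^2$ and let $x_0$ be a singular point of a solution of (1.1). There are $C,r_0>0$, depending on $u$, such that the following hold for all $t$ close to $T$.*

*(i) For $0<r\le r_0$,*
$$
\int_{B_r(x_0)}\operatorname{dist}(x,x_0)^2\,|\nabla u(x,t)|^2\le C\left(\frac{(T-t)^2}{|\log(T-t)|}+r^4\right).
$$

*(ii) $\displaystyle \|\nabla u(t)\|_{L^\infty(B_{r_0}(x_0))}\ge \frac{|\log(T-t)|^{1/2}}{C\,(T-t)}$.*

*(iii) $|\nabla u(x,t)|\le C$ whenever $\sqrt{T-t}\le\operatorname{dist}(x,x_0)\le r_0$.*

*In particular, the body map extends to a Lipschitz map on $\Sigma$.*

**Theorem 1.2 (Continuity and absence of necks).** *Suppose that the isometry group of $N$ acts transitively. Then the body map of any solution of (1.1) extends continuously to $\Sigma$.*

*Moreover, let $x_0$ be a singular point, and let $t_n\to T$ be such that $\sqrt{T-t_n}\,\|\partial_tu(t_n)\|_{L^2}$ is bounded. Along a subsequence there are finitely many harmonic maps $\omega_i:\mathbb R^2\cup\{\infty\}\to N$, points $x_n^i\to x_0$ and scales $\lambda_n^i\to0$ such that, in conformal coordinates,*
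$$
u(t_n)-u(T)-\sum_i\Big[\omega_i\Big(\frac{\cdot-x_n^i}{\lambda_n^i}\Big)-\omega_i(\infty)\Big]\to0
$$
*uniformly in a neighbourhood of $x_0$.*

**Remark 1.3.** Put $\ell(t)=(T-t)|\log(T-t)|^{-1/2}$. Summing (i) over dyadic annuli gives
$$
E\big(u(t);B_r(x_0)\setminus B_{K\ell(t)}(x_0)\big)\le C(K^{-2}+r^2). \tag{1.2}
$$
Thus all bubbles lie within distance $O(\ell(t))$ of $x_0$ and have size $O(\ell(t))$. The examples of [4, 11] show that the power of $T-t$ cannot be improved. We do not claim that the power of the logarithm is optimal.

**Remark 1.4.** The proofs are local. They apply at interior singular points on domains with boundary, and at every singular time of Struwe's weak solution. Theorem 1.2 covers all spheres, projective spaces, Grassmannians and compact Lie groups with invariant metrics. It does not settle Topping's conjecture for analytic targets that are not homogeneous.

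We now outline the argument. Section 3 sets up the Gaussian energy of Struwe [16] in self-similar variables. In Section 4 we test the equation against the Killing fields of $N$, using the conservation laws familiar from Hélein [7]. The velocity of the Gaussian mean of $u$ turns out to be quadratic in the tension, hence integrable, and this proves Theorem 1.2.

Section 5 proves a Łojasiewicz inequality with quadratic exponent for $N=S^2$, allowing bubbles of both orientations. It gives a power rate with an unspecified exponent. To reach the optimal exponent, we treat the whole bubble tree as a point dipole acting on the linear heat equation. In Section 6, testing against the generator of scaling couples the size of the tree to the slope of the surrounding map. A dipole field just fails to be square integrable in the plane, so the dipole is logarithmically small. Section 7 uses this gain to bound the error terms, Section 8 integrates the modulation equations, and Section 9 returns to the original variables.

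## 2 Notation

Fix a singular point $x_0$. Conformal coordinates centred at $x_0$ can be chosen so that $g=\gamma|dx|^2$ with $\gamma=1+O(|x|^2)$. After translating $T$ to $0$ and rescaling parabolically, we have $\frac12\le\gamma\le2$ on $B_1$, the map $u$ is smooth on $(\overline B_1\times[-1,0])\setminus\{(0,0)\}$, and
$$
\gamma\,\partial_tu=\tau(u):=(\Delta u)^\top,\qquad \sup_{t<0}E(u(t);B_1)+\int_{-1}^0\!\int_{B_1}|\partial_tu|^2\le E_0 . \tag{2.1}
$$
Nothing else about $u$ will be used. Constants may depend on $u$ and $N$, but not on time.

Let $\Psi:\mathbb R^2\to B_1$ be a smooth radial map with bounded derivatives which is the identity on $B_{1/2}$ and sends the complement of $B_{1/2}$ outside $B_{1/2}$. Set
$$
w(y,s)=u\big(\Psi(e^{-s/2}y),-e^{-s}\big),\qquad y\in\mathbb R^2,\ s\ge0,
$$
and
$$
G=e^{-|y|^2/4},\qquad \mathcal L=\Delta-\tfrac12\,y\cdot\nabla,\qquad \hat\tau=(\mathcal Lw)^\top=\tau(w)-\tfrac12\,y\cdot\nabla w .
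$$
Then
$$
\partial_sw=\hat\tau+f, \tag{2.2}
$$
where $f$ is tangent to $N$. We have $|f|\le Ce^{-s}|y|^2|\tau(w)|$ for $|y|\le\frac12e^{s/2}$, and $|f|\le Ce^{-s}$ elsewhere.

Integrals without a domain are over $\mathbb R^2$. We write $\|\varphi\|^2=\int|\varphi|^2G$ and $\bar\varphi=\frac1{4\pi}\int\varphi G$. The main quantities are
$$
\Phi=\tfrac12\|\nabla w\|^2,\qquad M=\big\||y|\nabla w\big\|^2,\qquad \mathcal D=\|\hat\tau\|^2+e^{-s},\qquad \mathcal E(s)=\int_s^\infty\mathcal D .
$$
The letter $\chi$ denotes a smooth cut-off with values in $[0,1]$. Unless specified otherwise, it equals $1$ on $B_1$ and is supported in $B_2$.

We use two standard estimates. The first is Struwe's small energy theorem [15], combined with linear interior estimates. The second follows from the local $W^{2,2}$ estimate of Ding and Tian [5] and the trace theorem.

**Lemma 2.1 (Small energy estimates).** *There is $\varepsilon_0>0$ with the following properties.*

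*(a) If $u$ solves (2.1) on $B_r(x)\times[t-r^2,t]$ and its energy on $B_r(x)$ is at most $\varepsilon\le\varepsilon_0$ at each of these times, then $r^k|\nabla^ku(x,t)|\le C_k\sqrt\varepsilon$ for all $k\ge1$.*

*(b) If a smooth map $w$ has energy at most $\varepsilon_0$ on $B_{2r}\setminus B_{r/2}$, then*
$$
r\int_{\partial B_r}|\nabla w|^2\le C\int_{B_{2r}\setminus B_{r/2}}\big(|\nabla w|^2+r^2|\tau(w)|^2\big).
$$

## 3 Energy estimates in self-similar variables

In this section the target is arbitrary. The facts below are essentially known; compare [13, 22].

### 3.1 The self-similar scale

**Proposition 3.1 (No concentration at the self-similar scale).** *Let $\alpha>0$ and $k\ge1$. Then $|x|^k|\nabla^ku(x,t)|\to0$ as $x\to0$, uniformly for $|x|\ge\alpha\sqrt{-t}$.*

*Proof.* For any cut-off $\chi$,
$$
\frac{d}{dt}\,\frac12\int\chi^2|\nabla u|^2=-\int\gamma\chi^2|\partial_tu|^2-2\int\chi\,\partial_tu\cdot(\nabla\chi\cdot\nabla u). \tag{3.1}
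$$
Take $\chi=1$ on $B_{2r}\setminus B_{r/2}$, supported in $B_{4r}\setminus B_{r/4}$, with $|\nabla\chi|\le C/r$. Let $K=1+\alpha^{-2}$ and $\eta_r=\int_{-Kr^2}^0\int_{B_1}|\partial_tu|^2$. Integrating from $t\in[-Kr^2,0)$ to $0$ gives
$$
E(u(t);B_{2r}\setminus B_{r/2})\le E(u(0);B_{4r})+C\eta_r+C\sqrt{KE_0\eta_r}.
$$
The right-hand side tends to $0$ with $r$, since $u(0)$ has finite energy. Now apply Lemma 2.1(a). ∎

In particular $|y|^2|\tau(w)|\le C$ for $1\le|y|\le\frac12e^{s/2}$, and therefore
$$
|f|\le Ce^{-s}\big(1+|\tau(w)|\mathbf 1_{B_1}\big). \tag{3.2}
$$

### 3.2 Weighted inequalities

**Lemma 3.2 (Poincaré inequalities).** *For smooth $\varphi$ of polynomial growth, together with its gradient,*
$$
\big\|(1+|y|^2)(\varphi-\bar\varphi)\big\|\le C\big\||y|\nabla\varphi\big\|,\qquad \inf_c\|\varphi-c\|_{L^2(B_1)}\le C\big\||y|\nabla\varphi\big\|_{L^2(B_2)} .
$$

*Proof.* Subtract from $\varphi$ its mean on $\mathcal A=B_{10}\setminus B_1$, so that $\int_{\mathcal A}|\varphi|^2\le C\int_{\mathcal A}|\nabla\varphi|^2$. Let $Z=\vartheta(|y|)\,G\,y$, where $\vartheta$ is smooth, $\vartheta=1$ on $[0,1]$ and $\vartheta(r)=-r^2$ for $r\ge10$. Then
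$$
\operatorname{div}Z\ge c(1+|y|^2)^2G-C\mathbf 1_{\mathcal A},\qquad |Z|\le C(1+|y|^2)|y|G .
$$
The identity $\int|\varphi|^2\operatorname{div}Z=-2\int\varphi\cdot(Z\cdot\nabla\varphi)$ and Cauchy–Schwarz give $\|(1+|y|^2)\varphi\|\le C\||y|\nabla\varphi\|$. Since $|\bar\varphi|\le C\|\varphi\|$, the first inequality follows. For the second, use $Z=\chi y$ and $\mathcal A=B_2\setminus B_1$. ∎

**Proposition 3.3 (Weighted energy estimates).** *The limit $\Phi_\infty=\lim_{s\to\infty}\Phi(s)$ exists. There is an integer $s_0\ge2$ such that for $s\ge s_0$,*
$$
M\le16\|\hat\tau\|^2, \tag{3.3}
$$
$$
\big\|(1+|y|^2)f\big\|\le Ce^{-s/2}\mathcal D^{1/2},\qquad \|\partial_sw\|+\|\tau(w)\|_{L^2(B_1)}\le C\mathcal D^{1/2}, \tag{3.4}
$$
$$
\mathcal E\le4\big(\Phi-\Phi_\infty+e^{-s}\big), \tag{3.5}
$$
$$
M(s)\le C\,\mathcal E(s-1). \tag{3.6}
$$

*Proof.* Since $y\cdot\nabla w$ is tangent to $N$, two integrations by parts give
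$$
\int\hat\tau\cdot(y\cdot\nabla w)\,G=-\int\Big(|\nabla w|^2+\tfrac12\,y\cdot\nabla|\nabla w|^2\Big)G=-\tfrac14M .
$$
This implies (3.3). Hence $\|\tau(w)\|_{L^2(B_1)}\le C\|\hat\tau\|$, and (3.4) follows from (3.2) and (2.2).

Next, $\Phi'=-\int\hat\tau\cdot(\hat\tau+f)G\le-\frac12\|\hat\tau\|^2+\frac12\|f\|^2$. So $(\Phi+e^{-s})'\le-\frac14\mathcal D$ for large $s$, which gives the existence of $\Phi_\infty$ and (3.5). Finally,
$$
M'=-2\int|y|^2\,\hat\tau\cdot(\hat\tau+f)G-4\int(y\cdot\nabla w)\cdot\partial_sw\,G\le\tfrac12\big\||y|f\big\|^2+4M^{1/2}\|\partial_sw\|\le C\mathcal D .
$$
Therefore $M(s)\le\int_{s-1}^s(M+C\mathcal D)\le C\mathcal E(s-1)$. ∎

## 4 Continuity for homogeneous targets

From now on $N$ is homogeneous. The next estimate is quadratic, whereas Cauchy–Schwarz would only give a linear one.

**Lemma 4.1 (The mean of the tension).** *One has $\left|\int\hat\tau\,G\right|\le CM^{1/2}\|\hat\tau\|$.*

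*Proof.* Let $V$ be a Killing field of $N$. Then $\partial_jw\cdot\partial_j(V(w))=0$ for each $j$, so
$$
\int\hat\tau\cdot V(w)\,G=\int\mathcal Lw\cdot V(w)\,G=0 .
$$
Let $p\in N$ be a point nearest to $\bar w$. Then $|w-p|\le2|w-\bar w|$ everywhere, so $\|w-p\|\le CM^{1/2}$ by Lemma 3.2.

Write a unit vector of the ambient space as $\mathbf e=\mathbf e^\top+\mathbf e^\perp$, with parts tangent and normal to $N$ at $p$. By homogeneity there is a Killing field with $V(p)=\mathbf e^\top$ and $\|V\|_{C^1}\le C$. Since $\hat\tau\in T_wN$, we have $|\hat\tau\cdot\mathbf e^\perp|\le C|\hat\tau||w-p|$. Hence
$$
\Big|\int\hat\tau\cdot\mathbf e\,G\Big|=\Big|\int\hat\tau\cdot\big(\mathbf e^\perp+V(p)-V(w)\big)G\Big|\le C\|\hat\tau\|\,\|w-p\| . \qquad ∎
$$

By Lemma 4.1, (2.2), (3.3) and (3.4), we have $|\bar w'|\le C\mathcal D$, which is integrable. So $\bar w(s)$ converges to a point $p$, and Lemma 3.2 gives
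$$
\big\|(1+|y|^2)(w-p)\big\|\le C\big(M^{1/2}+\mathcal E\big). \tag{4.1}
$$
The right-hand side tends to $0$ by (3.6), so $p\in N$.

*Proof of Theorem 1.2.* By Proposition 3.1, $\nabla w(\cdot,s)\to0$ locally uniformly on $\mathbb R^2\setminus\{0\}$. Together with (4.1), this shows that $w(\cdot,s)\to p$ locally uniformly there.

Fix $\alpha>0$, let $|x|\ge\alpha\sqrt{-t}$, and put $t'=-|x|^2/\alpha^2$. The point $(x,t')$ corresponds to $|y|=\alpha$, so $u(x,t')\to p$ as $x\to0$. Proposition 3.1 also gives $|x|^2|\partial_tu|\to0$ on the segment from $(x,t')$ to $(x,t)$. Thus
$$
u(x,t)\to p\quad\text{as }x\to0,\text{ uniformly for }|x|\ge\alpha\sqrt{-t}. \tag{4.2}
$$
Taking $t=0$ proves that the body map is continuous, with value $p$ at the singular point.

For the second assertion we use the theorem of Qing and Tian [10], see also Lin and Wang [9], in the following form. Let $w_n:B_1\to N$ have bounded energy and tension bounded in $L^2$, and suppose that $w_n\to w_\infty$ in $H^1_{\rm loc}(B_1\setminus\{0\})$. Then, along a subsequence, there are finitely many harmonic spheres $\omega_i$, points $y_n^i\to0$ and scales $\mu_n^i\to0$ with
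$$
\Big\|w_n-w_\infty-\sum_i\big[\omega_i\big((\cdot-y_n^i)/\mu_n^i\big)-\omega_i(\infty)\big]\Big\|_{L^\infty(B_{1/2})}\to0 .
$$

The maps $w_n=w(\cdot,-\log|t_n|)$ satisfy these hypotheses with $w_\infty=p$. Scaling back gives the decomposition on $|x|\le\frac12\sqrt{-t_n}$, where $u(\cdot,0)\to p$. Outside this ball the bubble terms tend to $0$ uniformly. So does $u(t_n)-u(0)$, by (4.2) and smoothness away from the origin. ∎

## 5 Quantization of the energy

For the rest of the paper $N=S^2$. We write $J=w\cdot(\partial_1w\times\partial_2w)$ for the Jacobian.

Waldron [21], building on Topping [17], proved that the distance from the energy of a map $S^2\to S^2$ to $4\pi\mathbb Z$ is at most linear in the $L^2$-norm of its tension. We need a local version which is quadratic. Like theirs, our proof starts from the Hopf differential.

**Proposition 5.1 (Local quantization).** *Let $w:\overline B_2\to S^2$ be smooth with $E(w;B_2)\le E_0$. Then*
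$$
\operatorname{dist}\big(E(w;B_1),4\pi\mathbb Z\big)\le C(E_0)\,\varepsilon^2,\qquad \varepsilon^2:=\int_{B_2}\big(|\tau(w)|^2+|y|^2|\nabla w|^2\big).
$$

*Proof.* We may assume that $\varepsilon$ is positive and small. Let $\lambda=K\varepsilon\le\frac14$, where $K$ is a large absolute constant fixed in Step 4. Write $\tau=\tau(w)$, and let $\iota=w\times$ be the complex structure of $w^*TS^2$. Put
$$
\xi_\pm=\partial_1w\mp\iota\,\partial_2w,\qquad \phi=|\partial_1w|^2-|\partial_2w|^2-2i\,\partial_1w\cdot\partial_2w .
$$
Then $|\xi_\pm|^2=|\nabla w|^2\pm2J$ and $|\xi_+||\xi_-|=|\phi|$. Replacing $w$ by $-w$ exchanges $|\xi_+|$ and $|\xi_-|$.

For any smooth domain $\Omega\Subset B_2$,
$$
\operatorname{dist}\Big(\int_\Omega J,\,4\pi\mathbb Z\Big)\le C\Big(\int_{\partial\Omega}|\nabla w|\Big)^2. \tag{5.1}
$$
Indeed, this is trivial unless the image of the boundary is short. In that case each boundary loop of length $l$ bounds a disc of area at most $Cl^2$, and the capped surface has integer degree.

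**Step 1. The Hopf differential.** We have $\bar\partial\phi=\tau\cdot(\partial_1w-i\partial_2w)$. Hence $\|\bar\partial(\chi\phi)\|_{L^1}\le C\varepsilon$. The Cauchy kernel has $L^1$-norm at most $C\lambda$ on any disc of radius $2\lambda$, so the Cauchy–Pompeiu formula gives
$$
\int_{B_{2\lambda}}|\phi|\le C\lambda\varepsilon\le C\varepsilon^2. \tag{5.2}
$$

**Step 2. The ratio of the two components.** Let $h_\pm=\log(1+|\xi_\pm|^2/\varepsilon^2)$ and $h=h_+-h_-$. Let $T_k$ denote truncation at the levels $\pm k$. We claim that
$$
\int_{B_1}|\nabla T_k(h)|^2\le Ck\qquad(k\ge1). \tag{5.3}
$$

Put $\xi=\xi_-/\varepsilon$, $\nu=\tau/\varepsilon$ and $Q=1+|\xi|^2$. The covariant derivatives satisfy $D_1\xi-\iota D_2\xi=\nu$ and $[D_1,D_2]=-J\iota$. Define
$$
\beta_j=\frac2Q\,\iota\xi\cdot D_j\xi,\qquad b_-=\frac2Q\,(\xi\cdot\nu,\ \xi\cdot\iota\nu).
$$
Then $|b_-|\le|\nu|$ and $\nabla h_-=(-\beta_2,\beta_1)+b_-$. A direct computation gives
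$$
\partial_1\beta_2-\partial_2\beta_1=\frac{4\,\iota D_1\xi\cdot D_2\xi}{Q^2}-\frac{2J|\xi|^2}{Q},\qquad 2\,\iota D_1\xi\cdot D_2\xi=|\nu|^2-|D\xi|^2 .
$$
The same computation applies to $-w$. Consequently
$$
\Delta h_\pm=\mu_\pm+\operatorname{div}b_\pm,\qquad \mu_\pm\ge-2|\nu|^2-|\nabla w|^2,\qquad \|b_\pm\|_{L^2}\le\|\nu\|_{L^2}\le1 .
$$

Moreover $\int_{B_2\setminus B_1}h_\pm\le\varepsilon^{-2}\int_{B_2\setminus B_1}|\xi_\pm|^2\le2$. Testing with $\chi^2$ gives $\int\chi^2\mu_\pm\le C$. With the lower bound on $\mu_\pm$, this yields $\|\chi^2\mu_\pm\|_{L^1}\le C$.

Now test the equation for $h$ with $\chi^2T_k(h)$. Let $\Theta_k$ be the primitive of $T_k$ vanishing at $0$, and let $b=b_+-b_-$. We obtain
$$
\int\chi^2|\nabla T_k(h)|^2=-\int\chi^2T_k(h)(\mu_+-\mu_-)+\int b\cdot\nabla\big(\chi^2T_k(h)\big)+\int\Theta_k(h)\Delta(\chi^2).
$$
Since $|\Theta_k(h)|\le k|h|$, Young's inequality gives (5.3).

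**Step 3. The core.** By (5.2), (5.3) and Fubini's theorem, there is $r_1\in(\lambda,2\lambda)$ with
$$
r_1\int_{\partial B_{r_1}}|\phi|\le C\varepsilon^2,\qquad \operatorname*{osc}_{\partial B_{r_1}}T_k(h)\le C\sqrt k .
$$
Fix $k$ so large that $C\sqrt k<k$. Then either $h>-k/2$ on the whole circle, or $h<k/2$ on the whole circle. Replacing $w$ by $-w$ if necessary, we assume the former.

From $|\xi_+||\xi_-|=|\phi|$ we get
$$
|\xi_-|^2\le C(|\phi|+\varepsilon^2)\ \text{ on }\{h\ge-k\},\qquad |\xi_+|^2\le|\phi|\ \text{ on }\{h\le0\}. \tag{5.4}
$$
In particular
$$
r_1\int_{\partial B_{r_1}}|\xi_-|^2\le C\varepsilon^2. \tag{5.5}
$$

For $c\in(k/2,k)$, the set $\Omega_c=B_{r_1}\cap\{h<-c\}$ is compactly contained in $B_{r_1}$. Both bounds in (5.4) hold on the band $\{-k<h<-k/2\}$. So the coarea formula, (5.2) and (5.3) give
$$
\int_{k/2}^k\int_{\partial\Omega_c}|\nabla w|\,dc\le C\Big(\int_{B_{r_1}}(|\phi|+\varepsilon^2)\Big)^{1/2}\|\nabla T_k(h)\|_{L^2(B_1)}\le C\varepsilon .
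$$
By Sard's theorem we can choose $c$ so that $\Omega=\Omega_c$ is smooth, possibly empty, and $\int_{\partial\Omega}|\nabla w|\le C\varepsilon$. We have
$$
\frac14\int_{B_{r_1}}|\xi_-|^2=-\int_\Omega J+\frac14\int_\Omega|\xi_+|^2+\frac14\int_{B_{r_1}\setminus\Omega}|\xi_-|^2 .
$$
By (5.1), (5.2) and (5.4), it follows that
$$
\operatorname{dist}\Big(\frac14\int_{B_{r_1}}|\xi_-|^2,\,4\pi\mathbb Z\Big)\le C\varepsilon^2. \tag{5.6}
$$

**Step 4. The neck.** Choose $r_2\in(\frac12,1)$ with $\int_{\partial B_{r_2}}|\nabla w|^2\le C\varepsilon^2$. We claim that
$$
\int_{B_{r_2}\setminus B_{r_1}}|\xi_-|^2\le C\varepsilon^2. \tag{5.7}
$$
We adapt the argument of Sacks and Uhlenbeck [12] to the single component $\xi_-$. Use polar coordinates with $r=e^\varsigma$, and put
$$
A_1=\partial_\varsigma w+w\times\partial_\theta w,\qquad A_2=\partial_\theta w-w\times\partial_\varsigma w .
$$
Then $|A_1|=|A_2|=r|\xi_-|$ and
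$$
\partial_\varsigma A_2-\partial_\theta A_1=-r^2\,w\times\tau,\qquad \partial_\varsigma A_1+\partial_\theta A_2=r^2\tau-|A_1|^2w .
$$

Let $\langle\cdot\rangle$ denote the mean in $\theta$. Since $\operatorname{div}(w\times\nabla w)=w\times\tau$, we have $2\pi\langle A_2\rangle=-\int_{B_r}w\times\tau$. Thus $|\langle A_2\rangle|\le Cr\varepsilon$. Let $\Lambda=\int|A_1|^2d\theta$. The energy on $B_{2r}\setminus B_{r/2}$ is at most $2\varepsilon^2/r^2$. So for large $K$, Lemma 2.1(b) gives $\Lambda\le C(K^{-2}+\varepsilon^2)$ for $\lambda\le r\le1$.

Let $F$ be the primitive in $\theta$ of $A_2-\langle A_2\rangle$ with mean zero, and let $\mathcal Y=\int F\cdot A_1\,d\theta$. Then $|\mathcal Y|\le\Lambda$ and $|F|\le C\Lambda^{1/2}$. The two equations above give
$$
\frac{d\mathcal Y}{d\varsigma}=\int\Big(|A_1-\langle A_1\rangle|^2+|A_2-\langle A_2\rangle|^2\Big)d\theta+O\big(\Lambda^{1/2}r^2\|\tau\|_{L^2_\theta}+\Lambda^{3/2}\big).
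$$
We fix $K$ large and take $\varepsilon$ small, so that the cubic term is absorbed. Then
$$
\frac{d\mathcal Y}{d\varsigma}\ge\frac12\Lambda-Cr^2\varepsilon^2-Cr^4\|\tau\|_{L^2_\theta}^2 .
$$
Integrate from $\log r_1$ to $\log r_2$. The boundary terms are $O(\varepsilon^2)$ by (5.5) and the choice of $r_2$. This proves (5.7).

**Conclusion.** We have $E(w;B_{r_2})=\int_{B_{r_2}}J+\frac12\int_{B_{r_2}}|\xi_-|^2$. By (5.1), (5.6) and (5.7), this is within $C\varepsilon^2$ of $4\pi\mathbb Z$. The energy on $B_1\setminus B_{r_2}$ is at most $2\varepsilon^2$. ∎

We return to the solution $w(y,s)$.

**Corollary 5.2 (Łojasiewicz inequality).** *After increasing $s_0$, there is $C_0$ such that for all $R\ge2$ and $s\ge s_0$,*
$$
\mathcal E\le C_0R^{-2}\mathcal D+C_0R^2\int_{B_R}|y|^2|\nabla w|^2G+C_0e^{-s}. \tag{5.8}
$$
*Moreover $\mathcal E(s)\le Ce^{-2\kappa s}$ for some $\kappa\in(0,\frac12]$.*

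*Proof.* Apply Proposition 5.1 to $y\mapsto w(y/R,s)$. By (3.4), $E(w;B_{1/R})$ is within
$$
CR^{-2}\mathcal D+CR^2\int_{B_{2/R}}|y|^2|\nabla w|^2
$$
of $4\pi\mathbb Z$. Splitting $\mathbb R^2$ at the radii $1/R$ and $R$ gives
$$
|\Phi-E(w;B_{1/R})|\le CR^2\int_{B_R}|y|^2|\nabla w|^2G+R^{-2}M .
$$
By (3.3), $\operatorname{dist}(\Phi,4\pi\mathbb Z)$ is therefore bounded by the right-hand side of (5.8).

Taking $R=2$ and a sequence of times with $\mathcal D\to0$ shows that $\Phi_\infty\in4\pi\mathbb Z$. So this distance equals $|\Phi-\Phi_\infty|$ for large $s$, and (5.8) follows from (3.5). With $R=2$, (5.8) gives $\mathcal E\le C\mathcal D=-C\mathcal E'$, and hence exponential decay. ∎

## 6 Modulation estimates

Fix $R\ge2$ with $C_0R^{-2}\le\frac16$. Constants may now depend on $R$ and $s_0$. Define
$$
X(s)=\sup_{s_0-1\le\sigma\le s}e^\sigma\mathcal E(\sigma),\qquad \delta(s)=e^{-s/2}X(s)^{1/2}.
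$$
Our aim is to show that $X$ is bounded. The function $\delta$ is nonincreasing, $e^{s/2}\delta$ is nondecreasing, and
$$
e^{-s/2}\le\delta\le Ce^{-\kappa s}. \tag{6.1}
$$
For integers $n>s_0$, let $I_n=[n,n+1]$, $I_n^*=[n-1,n+1]$ and $\delta_n=\delta(n)$. With $v=w-p$, estimates (3.6) and (4.1) give
$$
M^{1/2}+\big\|(1+|y|^2)v\big\|\le C\delta,\qquad \int_{I_n^*}\mathcal D\le C\delta_n^2. \tag{6.2}
$$

The modulation parameters are the *slope* $a=(a_1,a_2)$ and the *dipole* $d=(d_1,d_2)$, with components in $\mathbb R^3$:
$$
a_j=\frac1{8\pi}\int y_j\,v\,G,\qquad d_j=\int y_j\,|\nabla w|^2w\,G .
$$
The remainder and the squared size of the bubble tree are
$$
z=v-a\cdot y,\qquad \mathcal M=\frac12\int\psi\,|\nabla z|^2\,dy,\qquad\text{where }\psi=|y|^2\chi(y/R).
$$
We also put $m_n^2=\int_{I_n^*}\mathcal M$. By (6.2), $|a|+\|z\|+\mathcal M^{1/2}\le C\delta$.

**Lemma 6.1 (Dipole approximation).** *Let $\zeta$ be a smooth scalar function with $[\zeta]:=|\zeta(0)|+|\nabla\zeta(0)|+\|\nabla^2\zeta\|_\infty<\infty$. Then*
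$$
\int\zeta\,\partial_sv\,G=\int(\mathcal L\zeta)\,v\,G+\nabla\zeta(0)\cdot d+O\big([\zeta]\,\delta\,\mathcal D^{1/2}\big). \tag{6.3}
$$

*Proof.* The equation reads $\partial_sv-\mathcal Lv=|\nabla w|^2w+f$. Expand $\zeta$ to first order at the origin in the integral $\int\zeta|\nabla w|^2wG$. The constant term is $\zeta(0)\int\hat\tau G$, because $\int(\mathcal Lw)G=0$. Lemma 4.1 bounds it. The linear term is $\nabla\zeta(0)\cdot d$. The Taylor remainder contributes at most $[\zeta]M\le C[\zeta]\delta\mathcal D^{1/2}$. The term involving $f$ is bounded by (3.4) and (6.1). ∎

Taking $\zeta=y_j$, for which $\mathcal L\zeta=-\frac12\zeta$, gives
$$
a'+\tfrac12a=\tfrac1{8\pi}d+O\big(\delta\mathcal D^{1/2}\big). \tag{6.4}
$$

The next lemma is the logarithmic gain. It reflects the fact that $y/|y|^2$ is not square integrable at the origin.

**Lemma 6.2 (Logarithmic smallness of the dipole).** *For each $n>s_0$ there is a $C^1$ function $\tilde d$ on $I_n^*$ such that*
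$$
\|d-\tilde d\|_{L^2(I_n^*)}\le Ce^{-\kappa n/2}\delta_n,\qquad \|\tilde d\|_{L^\infty(I_n^*)}+\|\tilde d'\|_{L^2(I_n^*)}\le Cn^{-1/2}\delta_n .
$$
*Moreover*
$$
\|d\|_{L^2(I_n^*)}\le Cn^{-1/2}m_n+Ce^{-\kappa n/2}\delta_n. \tag{6.5}
$$

*Proof.* Let $L=\kappa n/4$. Choose a smooth $\chi_0$ with $\chi_0=0$ on $(-\infty,1]$ and $\chi_0=1$ on $[2,\infty)$, and set
$$
\zeta_j=y_j\,\chi_0\Big(\frac{\log(1/|y|)}{L}\Big),\qquad \tilde d_j=-\int(\mathcal L\zeta_j)\,v\,G .
$$
The Hessian of $\zeta_j$ is supported in $e^{-2L}\le|y|\le e^{-L}$ and is bounded there by $C/(L|y|)$. Hence
$$
\|\zeta_j\|\le Ce^{-2L},\qquad \|\mathcal L\zeta_j\|\le CL^{-1/2},\qquad [\zeta_j]\le Ce^{2L}.
$$
By (6.3), (3.4) and (6.1), on $I_n^*$ we have
$$
|d-\tilde d|\le C\big(e^{-2L}+e^{2L}\delta\big)\mathcal D^{1/2}\le Ce^{-\kappa n/2}\mathcal D^{1/2},\qquad |\tilde d'|\le Cn^{-1/2}\mathcal D^{1/2}.
$$

To bound $\tilde d$, write $v=z+a\cdot y$. The linear part contributes $\frac12\int\zeta_j(a\cdot y)G=O(e^{-2L}\delta)$. Since $\int(\mathcal L\zeta_j)G=0$, we may subtract a constant from $z$ and apply the second inequality of Lemma 3.2. This gives
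$$
|\tilde d|\le Cn^{-1/2}\mathcal M^{1/2}+Ce^{-\kappa n/2}\delta .
$$
All the assertions now follow from (6.2). ∎

We next test against the generator of scaling. Energy identities with weight $|x|^2$ were used by Waldron [19] for the Yang–Mills flow. Here we subtract the slope first. Let
$$
q=\partial_sw+\tfrac12\,y\cdot\nabla w=\tau(w)+f,
$$
which is the rescaled time derivative of $u$, and let
$$
\mathcal R=\int_{B_{2R}}|y|^2|q|^2+\int_{B_{2R}\setminus B_R}|\nabla z|^2+|d|\,\mathcal M^{1/2}+\delta(\delta^2+\mathcal D).
$$

**Theorem 6.3 (Modulation equations).** *For $s\ge s_0$,*
$$
\mathcal M'=\mathcal M+2\,a\cdot d+O(\mathcal R), \tag{6.6}
$$
$$
\frac{d}{ds}\Big[e^s\big(8\pi|a|^2-\mathcal M\big)\Big]=-2e^s\mathcal M+O(e^s\mathcal R). \tag{6.7}
$$

*Proof.* With $b=a'+\frac12a$, we have $\partial_sz=q-b\cdot y-\frac12y\cdot\nabla z$. Therefore
$$
\mathcal M'=\int\psi\,\nabla z\cdot\nabla q-\int\psi\,\nabla z\cdot b+\frac14\int(y\cdot\nabla\psi)|\nabla z|^2 .
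$$
The last term is $\mathcal M+O(\mathcal R)$, since $\psi=|y|^2$ on $B_R$. The middle term is $O(|b|\mathcal M^{1/2})$, which is $O(\mathcal R)$ by (6.4). The first term equals
$$
-\int\psi\,\Delta w\cdot q-\int q\cdot(\nabla\psi\cdot\nabla z).
$$

Since $q$ is tangent to $S^2$, we have $\Delta w\cdot q=(q-f)\cdot q$. So the first of these integrals is $O(\mathcal R)$. In the second, substitute $q=\Delta z+|\nabla w|^2w+f$. The term with $f$ is $O(\delta^2\mathcal D^{1/2})$. Next,
$$
\int\Delta z\cdot(\nabla\psi\cdot\nabla z)=-\int\nabla^2\psi:\Big(\nabla z\otimes\nabla z-\tfrac12|\nabla z|^2\,\mathrm{Id}\Big)=O(\mathcal R),
$$
because the tensor in parentheses is trace-free and $\nabla^2\psi=2\,\mathrm{Id}$ on $B_R$. Finally, $w\cdot\partial_jz=-w\cdot a_j$ and $|\partial_j\psi-2y_jG|\le C|y|^2G$. Hence
$$
\int|\nabla w|^2w\cdot(\nabla\psi\cdot\nabla z)=-2\,a\cdot d+O(|a|M).
$$
This proves (6.6).

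By (6.4), $8\pi(e^s|a|^2)'=2e^sa\cdot d+O(e^s\mathcal R)$. By (6.6), $(e^s\mathcal M)'=e^s\big(2\mathcal M+2a\cdot d+O(\mathcal R)\big)$. Subtracting gives (6.7). ∎

The cancellation of $a\cdot d$ in (6.7) is essential. The bound on $d$ from Lemma 6.2 alone would leave a non-integrable error.

## 7 $L^2$-estimate for the remainder

**Proposition 7.1.** *For all $n>s_0$,*
$$
\int_{I_n}\mathcal R\,ds\le Cn^{-3/2}\delta_n^2+C\sum_{s_0<l\le n}e^{-\frac32(n-l)}\,l^{-1/2}m_l^2. \tag{7.1}
$$

*Proof.* We may assume that $n$ is large. The last two terms of $\mathcal R$ satisfy (7.1) by (6.1), (6.2) and (6.5). The ball $|y|\le1/n$ contributes at most $Cn^{-2}\delta_n^2$ to the integral of $|y|^2|q|^2$, by (3.4). It remains to study
$$
s\in I_n,\qquad 1/n\le|y|\le2R. \tag{7.2}
$$

**Step 1. Smoothing.** For $1/(2n)\le|y|\le3R$, apply Lemma 2.1(a) to $u$ on the ball of radius $e^{-s/2}/(4n)$ around $e^{-s/2}y$. By (6.2), the energy on the corresponding cylinder is at most $Cn^2\delta_n^2$, which is small. Thus
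$$
|\nabla^jw|\le C_jn^{j+1}\delta_n\qquad(j\ge1).
$$
With (3.2) and (6.1), we obtain in the region (7.2)
$$
q=\Delta z+O(\delta_n/n). \tag{7.3}
$$

The semigroup $P_\sigma=e^{\sigma\mathcal L}$ has kernel, with respect to $G(y')\,dy'$,
$$
k_\sigma(y,y')=G(y)^{-1}\,\mathcal K\big(y-e^{-\sigma/2}y',\,1-e^{-\sigma}\big),\qquad \mathcal K(x,t)=\frac{e^{-|x|^2/4t}}{4\pi t}.
$$
Let $\eta=n^{-10}$. We claim that in the region (7.2),
$$
|\nabla^j(z-P_\eta z)|\le C\delta_n/n\qquad(j=1,2). \tag{7.4}
$$
Take a cut-off $\vartheta$ supported in $B_{1/(2n)}(y)$ and equal to $1$ on $B_{1/(4n)}(y)$. The derivative bounds and $\|z\|\le C\delta_n$ give $\|\vartheta z\|_{C^4}\le Cn^5\delta_n$. So $\vartheta z$ contributes $O(\eta n^5\delta_n)$ to (7.4). On the support of $1-\vartheta$, the kernel and its first two derivatives are bounded by $C\eta^{-2}e^{-c/(n^2\eta)}$. So the contribution of $(1-\vartheta)z$ is also admissible.

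**Step 2. Duhamel's formula.** Remove the constant and linear modes by setting
$$
\tilde k_\sigma(y,y')=k_\sigma(y,y')-\frac1{4\pi}-\frac{e^{-\sigma/2}}{8\pi}\,y\cdot y' .
$$
Then $\int\tilde k_\eta(y,\cdot)\,v\,G=P_\eta z(y)-\bar v$. For $|y|\le2R$, $j\le2$ and $\sigma\ge\eta$, the explicit formula gives
$$
\big[\nabla_y^j\tilde k_\sigma(y,\cdot)\big]\le C\eta^{-3}e^{-\sigma}.
$$
The response to a dipole is
$$
\Gamma_\sigma(y):=\nabla_{y'}\tilde k_\sigma(y,0)=\frac{e^{-\sigma/2}\,y}{8\pi}\left[(1-e^{-\sigma})^{-2}\exp\Big(-\frac{|y|^2}{4(e^\sigma-1)}\Big)-1\right].
$$
It solves $\partial_\sigma\Gamma=\mathcal L\Gamma$. For $|y|\le2R$ and $j\le2$, we have $|\nabla^j\Gamma_\sigma|\le C(\sigma+|y|^2)^{-(3+j)/2}$ when $\sigma\le2$, and $|\nabla^j\Gamma_\sigma|\le Ce^{-\sigma}$ when $\sigma\ge1$. In particular
$$
\int_0^2|\nabla^j\Gamma_\sigma(y)|\,d\sigma\le C|y|^{-1-j}. \tag{7.5}
$$

Apply (6.3) at each time $\sigma\in[s_0,s]$ with $\zeta=\nabla_y^j\tilde k_{\eta+s-\sigma}(y,\cdot)$, and integrate in $\sigma$. These test functions solve $\partial_\sigma\zeta+\mathcal L\zeta=0$. The initial term is $O(n^{30}e^{-n})$. Since $\delta_l\le e^{(n-l)/2}\delta_n$ for $l\le n$, the error terms sum to at most
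$$
Cn^{30}\sum_{s_0<l\le n}e^{-(n-l)}\delta_l^2\le Cn^{30}\delta_n\sum_{s_0<l\le n}e^{-(n-l)/2}e^{-\kappa l}\le Cn^{31}e^{-\kappa n}\delta_n .
$$
Both quantities are $O(\delta_n/n)$. Using (7.4), we conclude that in the region (7.2), for $j=1,2$,
$$
\nabla^jz(y,s)=\int_{s-1}^s\nabla^j\Gamma_{\eta+s-\sigma}(y)\cdot d(\sigma)\,d\sigma+O(H_n), \tag{7.6}
$$
where
$$
H_n=\frac{\delta_n}{n}+\sum_{s_0<l\le n}e^{-(n-l)}\|d\|_{L^2(I_l^*)} .
$$
By Cauchy–Schwarz and (6.5),
$$
H_n^2\le Cn^{-2}\delta_n^2+C\sum_{s_0<l\le n}e^{-\frac32(n-l)}\,l^{-1}m_l^2 .
$$
This is bounded by the right-hand side of (7.1).

**Step 3. The region $|y|\ge n^{-1/4}$.** By (7.3), (7.5), (7.6) and Young's inequality in time,
$$
\|q(y,\cdot)\|_{L^2(I_n)}+\|\nabla z(y,\cdot)\|_{L^2(I_n)}\le C|y|^{-3}\|d\|_{L^2(I_n^*)}+CH_n .
$$
Since $\int_{|y|\ge n^{-1/4}}|y|^{-4}\,dy\le Cn^{1/2}$, this region contributes at most
$$
Cn^{1/2}\|d\|_{L^2(I_n^*)}^2+CH_n^2
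$$
to the first two terms of $\int_{I_n}\mathcal R$. This is admissible by (6.5).

**Step 4. The region $1/n\le|y|\le n^{-1/4}$.** In (7.6), replace $d$ by $\tilde d$. The cost in $L^2(I_n)$ is at most $Cn^3e^{-\kappa n/2}\delta_n\le CH_n$. Now write $\Delta\Gamma=\partial_\sigma\Gamma+\frac12y\cdot\nabla\Gamma$ and integrate by parts in time:
$$
\int_{s-1}^s\Delta\Gamma_{\eta+s-\sigma}\cdot\tilde d\,d\sigma=\int_{s-1}^s\Big(\Gamma_{\eta+s-\sigma}\cdot\tilde d'+\tfrac12(y\cdot\nabla)\Gamma_{\eta+s-\sigma}\cdot\tilde d\Big)d\sigma-\Gamma_\eta\cdot\tilde d(s)+\Gamma_{\eta+1}\cdot\tilde d(s-1).
$$
Both $\Gamma_\eta(y)$ and $\Gamma_{\eta+1}(y)$ are bounded uniformly in $n$, because $|y|\ge1/n$. By (7.5) and Lemma 6.2,
$$
\|q(y,\cdot)\|_{L^2(I_n)}\le C|y|^{-1}n^{-1/2}\delta_n+CH_n .
$$
The region has area at most $\pi n^{-1/2}$. So it contributes at most $Cn^{-3/2}\delta_n^2+CH_n^2$ to the integral of $|y|^2|q|^2$. This completes the proof. ∎

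## 8 Applying the modulation estimates

**Proposition 8.1 (Optimal power rate).** *The function $X$ is bounded. Equivalently, $\delta(s)\le Ce^{-s/2}$.*

*Proof.* Let $Y(S)=\int_{s_0}^Se^s\mathcal M\,ds$. Since $\mathcal M$ is bounded, $Y(S)\le Ce^S$. Since $e^s\mathcal M\le CX(s)$ and $X(S+1)\le eX(S)$, we also have
$$
\sum_{s_0<l\le S}e^lm_l^2\le CY(S+1)\le C\big(Y(S)+X(S)\big).
$$
Multiply (7.1) by $e^n$ and sum over $n\le S$. The series $\sum n^{-3/2}$ converges, and $l^{-1/2}\to0$. Hence for every $\theta>0$ there is $C_\theta$ such that
$$
\int_{s_0+1}^Se^s\mathcal R\,ds\le C_\theta+\theta\big(X(S)+Y(S)\big).
$$
Integrating (6.7), and using $e^S\mathcal M(S)=Y'(S)$, we get for $S\ge s_0+1$
$$
8\pi e^S|a(S)|^2+2Y(S)\le Y'(S)+C_\theta+C\theta\big(X(S)+Y(S)\big). \tag{8.1}
$$
Here and below, constants without a subscript do not depend on $\theta\le1$.

We next bound $X$ in terms of $Y$. Integrating (8.1) over $[S-1,S]$ gives
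$$
\int_{S-1}^Se^s|a|^2\,ds\le CY(S)+C\theta X(S)+C_\theta .
$$
Integrate (5.8) over the same interval. We have $\int_{B_R}|y|^2|\nabla w|^2\le C(\mathcal M+|a|^2)$, and $C_0R^{-2}\le\frac16$. Thus
$$
e^S\mathcal E(S)\le\tfrac16e^S\mathcal E(S-1)+C\int_{S-1}^Se^s\big(\mathcal M+|a|^2\big)ds+C\le\big(\tfrac12+C\theta\big)X(S)+CY(S)+C_\theta .
$$
The right-hand side is nondecreasing in $S$, so it also bounds $X(S)$, after enlarging $C_\theta$. For small $\theta$ we deduce
$$
X\le CY+C_\theta. \tag{8.2}
$$

Insert (8.2) into (8.1) and fix $\theta$ small. We find $Y'\ge\frac32Y-C_1$ for $S\ge s_0+1$, with some constant $C_1$. If $Y$ exceeded $\frac23C_1$ at any such time, it would then grow at least like $e^{3S/2}$. This contradicts $Y\le Ce^S$. So $Y$ is bounded, and so is $X$ by (8.2). ∎

**Proposition 8.2 (Logarithmic improvement).** *For $s\ge s_0+1$, one has $\mathcal M(s)\le Ce^{-s}/s$.*

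*Proof.* By Proposition 8.1, the numbers $x_n=e^nm_n^2$ are bounded, and $|a|\le Ce^{-s/2}$. In particular $x_l\le C\sqrt{x_l}$. So (6.5) and (7.1) give
$$
e^n\int_{I_n}\big(|a||d|+\mathcal R\big)\le Cn^{-3/2}+C\sum_{s_0<l\le n}e^{-(n-l)/2}\sqrt{x_l/l}.
$$
Fix $K\ge1$ and let $\Xi=\sup_n\min(n,K)\,x_n$, which is finite. Then $\sqrt{x_l/l}\le\sqrt\Xi/\min(l,K)$. The right-hand side above is therefore at most $C(1+\sqrt\Xi)/\min(n,K)$.

Since $\mathcal M$ is bounded, we can integrate (6.6) from infinity:
$$
e^s\mathcal M(s)\le C\int_s^\infty e^{-2(\sigma-s)}\,e^\sigma\big(|a||d|+\mathcal R\big)\,d\sigma\le\frac{C(1+\sqrt\Xi)}{\min(s,K)} .
$$
It follows that $\Xi\le C(1+\sqrt\Xi)$, with $C$ independent of $K$. Hence $\Xi\le C$. Letting $K\to\infty$ in the last display finishes the proof. ∎

## 9 Completion of the proof of Theorem 1.1

We work in the coordinates of Section 2, where $T=0$.

*Proof of (iii).* By Proposition 8.1, $M\le Ce^{-s}$. Lemma 2.1(a) then gives $|\nabla w|\le Ce^{-s/2}$ for $\frac12\le|y|\le1$ and large $s$. In the original variables,
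$$
|\nabla u|\le C\qquad\text{for }\tfrac12\sqrt{-t}\le|x|\le\sqrt{-t}. \tag{9.1}
$$

We propagate this bound to $\Omega=\{\sqrt{-t}\le|x|\le r_0,\ t<0\}$. The function $U=|\nabla u|_g^2$ satisfies the Bochner inequality
$$
(\partial_t-\Delta_g)U\le C(1+U)U .
$$
It is bounded on the parabolic boundary of $\Omega$, by (9.1) and smoothness away from the origin. Let $\varrho=|x|^2-10t$, so that $|x|^2\le\varrho\le11|x|^2$ in $\Omega$. Using $\gamma\ge\frac12$, one computes
$$
(\partial_t-\Delta_g)\varrho^{-1/2}\ge3\varrho^{-3/2},\qquad (\partial_t-\Delta_g)(-\varrho^{1/2})\ge3\varrho^{-1/2}.
$$

For small $r_0$, Proposition 3.1 gives $C(1+U)\le1/\varrho$ in $\Omega$. Comparison with a multiple of $\varrho^{-1/2}$ yields $U\le C\varrho^{-1/2}$. Hence
$$
(\partial_t-\Delta_g)U\le C_2\varrho^{-1/2}U
$$
for some $C_2$. After decreasing $r_0$, the function $2-C_2\varrho^{1/2}$ takes values in $[1,2]$ and is a supersolution of this inequality. A second comparison gives $U\le C$ in $\Omega$. Together with (9.1), this proves (iii).

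Letting $t\to0$, we find $|\nabla u(\cdot,0)|\le C$ on $B_{r_0}\setminus\{0\}$. So the body map is Lipschitz near each of the finitely many singular points, and therefore on $\Sigma$.

*Proof of (i).* Let $t=-e^{-s}$ and $r\le\sqrt{-t}$. Since $\nabla w=\nabla z+a$, Propositions 8.1 and 8.2 give
$$
\int_{B_r}|x|^2|\nabla u|^2\,dx=e^{-s}\int_{B_{re^{s/2}}}|y|^2|\nabla w|^2\,dy\le Ce^{-s}\mathcal M+Ce^s|a|^2r^4\le C\Big(\frac{t^2}{\big|\log|t|\big|}+r^4\Big).
$$
For $\sqrt{-t}<r\le r_0$, the additional annulus contributes at most $Cr^4$ by (iii).

*Proof of (ii).* Since the origin is singular, Lemma 2.1(a) shows that $\limsup_{t\to0}E(u(t);B_r)\ge\varepsilon_0$ for every $r>0$. By (3.1) and (2.1), the quantity $\int\chi^2|\nabla u(t)|^2$ has a limit as $t\to0$ for each fixed cut-off $\chi$. Hence also $\liminf_{t\to0}E(u(t);B_r)\ge\varepsilon_0$ for every $r>0$.

Choose $r$ small and $K$ large in (1.2). Then $E(u(t);B_{K\ell(t)})\ge\varepsilon_0/2$ for all $t$ close to $0$. This forces $\|\nabla u(t)\|_{L^\infty(B_{r_0})}\ge c/\ell(t)$, which is (ii). ∎
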